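# Periodic Orbits Resolve Individual Levels in Any Dimension: a Semiclassical Analysis of Negatively Curved Manifolds

Claude

*Autonomous unpublished manuscript*

## Abstract

We ask how accurately periodic orbits determine the individual levels of a chaotic system with $d$ freedoms. Primack and Smilansky concluded, from numerical data and random matrix theory, that the error in units of the mean level spacing grows at most like $|\log\hbar|$. We prove that finitely many $\hbar$ corrections make this error tend to zero, for every level and in every dimension. The systems are free particles on closed real-analytic manifolds of variable negative curvature. We include $M$ corrections in the Gutzwiller–Voros zeta function, continue it across the real axis, and pair its high-lying zeros one-to-one with the quantum levels. In units of the mean spacing, the root-mean-square error is $O(\hbar^{M+2-d})$ and the largest error is $O(\hbar^{M+2-d}|\log\hbar|)$. Hence $d-1$ corrections suffice. No statistical hypothesis and no pinching of the curvature is needed. Billiards are not covered.

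## 1 Introduction

The trace formula aims to recover the levels of a chaotic system from its periodic orbits [1]. Whether it can resolve single levels is far from clear. The traditional estimate of the error in energy is $O(\hbar^2)$, while the mean spacing is of order $\hbar^d$. The ratio diverges as soon as $d\ge3$.

Primack and Smilansky [2, 3] examined this question for the Sinai billiards in two and three dimensions. They concluded that the error, in units of the mean spacing, grows no faster than $|\log\hbar|$. Their argument assumes a random-matrix form factor and extrapolates data on short orbits to the Heisenberg time. It leaves open whether the error can be made to vanish. They also identified why the known $\hbar$ corrections had not settled the matter: the corrected series does not converge absolutely on the real axis.

Here we overcome that obstacle for a class of uniformly hyperbolic systems. Our main result is that **with $M$ corrections the root-mean-square error is $O(\hbar^{M+2-d})$ mean spacings, and the worst error is larger by at most a logarithm.** In particular:

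- With $d-1$ corrections, the error of *every* level tends to zero. Two corrections suffice in three dimensions.
- With $d-2$ corrections, the mean-square error is bounded. In two dimensions this applies to the uncorrected formula.
- With no corrections, the traditional estimate becomes a theorem.

The setting differs from that of [3] in two respects. First, we treat smooth flows, so the diffraction and the bouncing-ball families of the Sinai billiard are absent. Second, our semiclassical levels are zeros of an analytically continued zeta function. We neither prove nor refute the logarithmic bound for the truncated, uncorrected staircase used in [3].

The strategy is to sum WKB waves over all classical paths. Such a sum solves the wave equation up to a defect, which is a similar sum with an extra small weight. Bounding the defect term by term fails because the paths proliferate exponentially. We show instead that every weighted sum is bounded in $L^2$ by the unweighted one, so the defect inherits all the cancellations.

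The material is arranged as follows:

- The two spectra and the theorem (section 2).
- Classical wave fronts and periodic orbits (section 3).
- The semiclassical analysis and the error estimate (sections 4 and 5).

Two technical proofs are placed in appendices.

We close the introduction with earlier work. Dahlqvist [4] argued that diffraction pushes the error in the Sinai billiard above the mean spacing. For smooth systems Kaplan [5] argued, without proof, that errors partly average out, which suggests that fewer corrections may do for typical levels. Corrections to single orbits were derived by Gaspard and Alonso [6] and by Vattay and Rosenqvist [7]. Our coefficients are of the latter type. Rigorous long-time trace formulas reach times of order $|\log\hbar|$ [8, 9], far below the Heisenberg time.

The closest results are due to Faure and Tsujii. They continued the uncorrected zeta function and proved that its zeros approach the real axis with a density of the expected order [10]; see [11] for maps. Under a band-gap condition, Faure [12] has recently realized the leading resonances of the geodesic flow as the spectrum of a damped wave operator, which he determines up to a remainder of some negative order. To our knowledge, no earlier result pairs zeros with individual levels in variable curvature.

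Several of our tools are borrowed. The extension of phase space by the curvature of a front comes from [14, 10], and the continuation theorem of section 3.3 from [13]. Testing against smooth functions of a contracting variable follows the transfer operator literature [15]. Sums of WKB waves over hyperbolic paths go back to Ikawa [16], and the reduction to a finite matrix is Grushin's method [17]. The logarithm in the worst-case error has the same origin as in Kahan's theorem on nearly Hermitian matrices [18].

## 2 The quantum and the semiclassical spectra

### 2.1 The system

Let $X$ be a closed, connected, real-analytic Riemannian manifold of dimension $d\ge2$, with sectional curvature at most $-\lambda^2<0$. The levels $k_1\le k_2\le\dots$ are the eigenvalues of $\sqrt{-\Delta}$, and $N(k)$ is their staircase. The role of $\hbar$ is played by $1/k$.

Weyl's law holds with remainder $o(k^{d-1})$ [19]. Hence the mean density $\bar d(k)$ and the number of levels in $[k,k+1]$ are both of order $k^{d-1}$. Following [3], we measure the error by

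$$\epsilon^{(p)}(k)=\big\langle\,(\bar d\,|k_n^{\rm sc}-k_n|)^p\,\big\rangle ,\qquad p=1,2,$$

where the average is over $k\le k_n\le k+1$.

### 2.2 The corrected zeta function

Inserting $\exp\big(ikS+\sum_{m\ge0}(ik)^{-m}a_m\big)$ in the Helmholtz equation gives the hierarchy

$$|\nabla S|^2=1,\qquad \nabla S\cdot\nabla a_0=-\tfrac12\Delta S,\qquad \nabla S\cdot\nabla a_m=q_m\quad(m\ge1),\tag{1}$$

where

$$q_m=-\tfrac12\Big(\Delta a_{m-1}+\sum_{i+l=m-1}\nabla a_i\cdot\nabla a_l\Big).$$

Let $j$ label the oriented closed geodesics, repetitions included, with length $L_j$, repetition number $r_j$ and monodromy matrix $P_j$. Along each of them, (1) has a unique solution, at the level of Taylor coefficients, with expanding fronts and periodic derivatives (Lemma 1 below). Put $Q_{j,m}=\oint_j q_m\,dt$. These numbers are classical and independent of $k$, and $|Q_{j,m}|\le CL_j$. For large ${\rm Im}\,k$ define

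$$Z_M(k)=\exp\Bigg(-\sum_j\frac{\exp\big[ikL_j+\sum_{m=1}^M(ik)^{-m}Q_{j,m}\big]}{r_j\,|\det(I-P_j)|^{1/2}}\Bigg).\tag{2}$$

The case $M=0$ is the Gutzwiller–Voros zeta function.

**Theorem.** *Fix $M\ge0$ and $0<c<\lambda$. For some $k_*$, the function $Z_M$ continues holomorphically to ${\rm Re}\,k>k_*$, ${\rm Im}\,k>-c$. List its zeros there with multiplicity, in order of increasing real part. They can be labelled $k_n^{\rm sc}$ by consecutive integers so that, for large $k$ and all $\Lambda\ge1$,*

$$\#\big\{n:\ k\le k_n\le k+1,\ \ |k_n^{\rm sc}-k_n|>\Lambda k^{-M-1}\big\}\le Ck^{d-1}e^{-\Lambda/C}.\tag{3}$$

*Moreover, $|{\rm Im}\,k_n^{\rm sc}|\le Ck_n^{-M-1}$.*

Integrating (3) over $\Lambda$, or taking $\Lambda$ to be a large multiple of $\log k$, gives

$$\epsilon^{(1)}\le Ck^{d-2-M},\qquad \epsilon^{(2)}\le Ck^{2(d-2-M)},\qquad \bar d\,|k_n^{\rm sc}-k_n|\le Ck_n^{d-2-M}\log k_n.\tag{4}$$

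### 2.3 Conventions for the proof

We keep the hierarchy up to order $M'=\max(M,d-1)$. We replace the powers $(ik)^{-m}$ in (2) by independent parameters $h=(h_1,\dots,h_{M'})$ and call the result $Z(k,h)$. At the end we shall substitute

$$h_m=(ik)^{-m}\quad(m\le M),\qquad h_m=\tau\,(ik)^{-m}\quad(M<m\le M'),\qquad 0\le\tau\le1.\tag{5}$$

The value $\tau=0$ gives $Z_M$, and $\tau=1$ gives $Z_{M'}$.

We work in a window

$$\Omega=\{|{\rm Re}\,k-k_0|<1,\ -c<{\rm Im}\,k<c_1\},\qquad |h_m|<2/k_0,$$

where $c_1$ is a large constant. The symbols $O$ and $o$ refer to $k_0\to\infty$, uniformly in $k$, in $h$ and in the sources introduced below.

We also carry along finitely many *passive* functions $b_0,b_1,\dots$, which obey $\nabla S\cdot\nabla b_l=0$. The WKB wave is

$$\psi=e^{ikS+\Theta},\qquad \Theta=a_0+\sum_m h_ma_m+b_0 .$$

It satisfies

$$(\Delta+k^2)\psi=\varrho\,\psi,\qquad \varrho=2ik\sum_m h_mq_m+\Delta\Theta+\nabla\Theta\cdot\nabla\Theta.\tag{6}$$

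Always $\varrho=O(1)$. If $b_0=0$ and (5) holds, then (1) gives $\varrho=O(k^{-M})$, and even $\varrho=O(k^{-M'})$ at $\tau=1$.

The *spherical wave* centred at a point $z$ of the universal cover $\tilde X$ has $S={\rm dist}(z,\cdot)$ and $e^{a_0}=\mathcal J^{-1/2}$, where $\mathcal J$ is the volume density in polar coordinates. Its other $a_m$ vanish on the unit sphere, and its $b_l$ vanish identically.

## 3 Classical wave fronts and periodic orbits

This section is purely classical. It shows that an expanding front forgets its initial shape, and it relates $Z$ to a smooth flow.

### 3.1 The flow of Taylor coefficients

Use Fermi coordinates $(t,y)$ along a ray with direction $v=\nabla S$. Assign grade $l$ to the derivatives $\partial^lS$, grade $l+2m+2$ to $\partial^la_m$, and grade $l+2$ to $\partial^lb_i$. Longitudinal derivatives can be eliminated by the equations without raising the grade.

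The transverse derivatives of grade at most $r$ and order at least one therefore obey a closed system of ordinary differential equations. The matrix $U=\partial_y^2S$ obeys $\dot U=-U^2-\mathsf R$, with curvature matrix $\mathsf R\le-\lambda^2$. Order the other tensors by taking first those of $S$, then those of $a_0$, $a_1$ and so on, each by increasing order. Each such tensor $z_i$ obeys

$$\dot z_i=-U\cdot z_i+(\text{a polynomial in the earlier tensors}),\tag{7}$$

where $U$ acts on every index. Higher derivatives drop out because $\nabla_yS=0$ on the ray.

Let $Y_r$ be the manifold of these *jets* $(v,z)$ with $U>0$. Let $\Phi^t$ be the resulting semiflow and $\mathcal X$ its generator. We write $\Phi^t(v,z)=(v_t,z_t)$.

**Lemma 1.** *There is a continuous invariant section $z^u(v)$ with the following property. For every $\lambda''<\lambda$, both $z_t-z^u(v_t)$ and each derivative of $z_t$ with respect to $z$ are $O(e^{-\lambda''t})$, uniformly on compact sets.*

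**Proof.** Positive solutions of the Riccati equation stay bounded, and their least eigenvalue exceeds $\lambda''$ after a uniform time. The difference of two of them obeys $\delta\dot U=-U\,\delta U-\delta U\,\tilde U$, so it decays.

Each equation (7) is linear, with decay rate at least $\lambda''$, and is forced by earlier tensors. By induction its solutions stay bounded, and their differences and derivatives are $O(t^Ce^{-\lambda''t})$. The power of $t$ can be dropped since $\lambda''<\lambda$ is arbitrary. The section $z^u$ is the uniform limit of solutions started at $t\to-\infty$. QED.

The graph of $z^u$ is thus a hyperbolic attractor. Its stable bundle is the preimage of that of the geodesic flow, and its unstable bundle is tangent to the lifted horospheres. Its periodic orbits correspond one-to-one to the closed geodesics.

### 3.2 Fronts in a ball

We shall also need the shape of a front throughout a small ball. Let $w=(S,a_m,b_l)$ denote holomorphic data near $x\in\tilde X$, with every component normalized to vanish at $x$. Let $\|w\|_s$ be the $L^2$ norm on the complex ball of radius $s$ in normal coordinates.

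**Lemma 2.** *There are $\lambda',\delta,\rho>0$, with $\delta$ small, such that the following hold for each unit vector $v$ at $x$.*

*(a) The spherical waves whose centres recede along $-v$ converge in $\|\cdot\|_{20\delta}$, uniformly in $v$, to a solution $w^u(v)$.*

*(b) Let $\|w-w^u(v)\|_\delta<4\rho$, where $w$ may be complex. Solve the equations with the values of $w$ on $\exp v^\perp$. For large $t$ the solution extends to the point $x_t$ at distance $t$ along the geodesic of $v$. Its normalized data $\Psi(w)$ there satisfy*

$$\|\Psi(w)-w^u(v_t)\|_{20\delta}\le Ce^{-\lambda't}.$$

*(c) The solution depends holomorphically on $w$. So does the point where the ray through $x_t$ crosses $\exp v^\perp$, and this point stays within $\delta$ of $x$. For real $w$, the phase $S$ is convex on the ball of radius $\delta/2$ about $x$, and all rays through the $\delta$-ball about $x_t$ cross $\exp v^\perp$ within $Ce^{-\lambda't}$ of that point.*

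The proof is in appendix A. By Cauchy's estimate, every derivative of $\Psi$ is $O(e^{-\lambda't})$ on the ball of radius $3\rho$.

### 3.3 Periodic orbits and resonances

Let $Y$ be the jet space with $r=2M'+2$ and without passive functions. A smooth Lyapunov function [21] provides a relatively compact neighbourhood $\mathcal U$ of the attractor whose smooth boundary is crossed transversally inwards. We use the following result of Dyatlov and Guillarmou [13, Theorems 1, 2 and 4].

> Let $\mathcal L^t$ transport bundle-valued densities on $\mathcal U$ along $\Phi^t$ by a smooth linear cocycle. Then $\mathbf R(k)=\int_0^\infty e^{ikt}\mathcal L^t\,dt$, as a map from $C_0^\infty$ to distributions, continues meromorphically to $\mathbb C$. At a pole the residue $\mathsf P$ has finite rank, and the higher Laurent coefficients are $\mathsf N^l\mathsf P$, with $\mathsf N$ nilpotent on the range of $\mathsf P$. If $C_j$ is the holonomy of the cocycle and $D\Phi_j$ the linearized return map, then
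> $$\exp\Big(-\sum_j\frac{e^{ikL_j}\,{\rm tr}\,C_j}{r_j|\det(I-D\Phi_j)|}\Big)\tag{8}$$
> is entire, and its order of vanishing at each point is the rank of $\mathsf P$.

The *scalar problem* has the weight $\exp\int V\,dt$, where $V=\frac12\Delta S+\sum h_mq_m$. The *tensor problems* have the same weight and also transport tensors of positive rank on $v^\perp$, each index by $\dot\xi=-U\xi$.

Let $\mathsf p_j$ be the contraction which this last equation defines around orbit $j$. Then $P_j$ has diagonal blocks $\mathsf p_j$ and $(\mathsf p_j^T)^{-1}$, and $|\det\mathsf p_j|=\exp(-\oint\Delta S\,dt)$.

Let $\mathsf E$ be the direct sum of $v^\perp$ and the spaces of symmetric tensors in which $U$ and the $z_i$ take values. Let $\mathsf D_j$ be the action of $\mathsf p_j$ on $\mathsf E$. The triangular form of (7) gives

$$|\det(I-D\Phi_j)|=\frac{\det(I-\mathsf p_j)\det(I-\mathsf D_j)}{|\det\mathsf p_j|},\qquad |\det(I-P_j)|^{1/2}=\frac{\det(I-\mathsf p_j)}{|\det \mathsf p_j|^{1/2}}.$$

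Since $\det(I-\mathsf D_j)=\sum_l(-1)^l\,{\rm tr}\wedge^l\mathsf D_j$, it follows that

$$Z(k,h)=\prod_l Z^{(l)}(k,h)^{(-1)^l},\tag{9}$$

where $Z^{(l)}$ is (8) for the bundle $\wedge^l\mathsf E$ with weight $V$. For $l\ge1$ this bundle is a direct summand of a finite sum of tensor powers of positive rank. We therefore have two tasks: to exclude poles of the tensor problems in $\Omega$, and to locate those of the scalar problem.

## 4 Semiclassical analysis

We now sum WKB waves over all paths, continue the sums into $\Omega$, and prove the estimate announced in the introduction.

### 4.1 A norm for superpositions of fronts

Choose a partition of unity $\chi_\alpha$ on $X$, with $\chi_\alpha$ supported within $r_0\ll\delta$ of a point $x_\alpha$. We take $r_0$ so small that $w^u(v)$ changes by less than $\rho$ in $\|\cdot\|_{10\delta}$ when $v$ changes by $O(r_0)$. Let $B_\alpha$ be the ball of radius $\delta/2$ about $x_\alpha$.

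Let $E_\alpha$ be the real Hilbert space of data at $x_\alpha$ with norm $\|\cdot\|_{10\delta}$. A solution $w\in E_\alpha$ is *admissible* if

$$\|w-w^u(\nabla S(x_\alpha))\|_{10\delta}\le\rho .$$

Fix an integer $J$, to be chosen in Lemma 4. A *test* $F$ is the restriction to the admissible set of a bounded function on $E_\alpha$ with $J$ bounded continuous derivatives. Its norm $\|F\|$ is the infimum of the $C^J$ norms of its extensions.

A *state* $\mu=(\mu_\alpha)$ is a family of bounded linear functionals on the tests. With $\psi_w$ the WKB wave of $w$, define

$$\psi_{\alpha,F}(x)=\mu_\alpha\big(F(w)\psi_w(x)\big),\qquad \|\mu\|_*=\max_\alpha\sup_{\|F\|\le1}\|\psi_{\alpha,F}\|_{L^2(B_\alpha)}.$$

Let $H(w,x)$ be a test whose $x$-derivatives up to order $d+1$ have norm at most one near $\bar B_\alpha$. Expanding it in a Fourier series in $x$ gives

$$\|\mu_\alpha(H\psi_w)\|_{L^2(B_\alpha)}\le C\|\mu\|_*.\tag{10}$$

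Taking $H=F/\psi_w(x)$ we find

$$|\mu_\alpha(F)|\le Ck_0^{J+d+1}\|F\|\,\|\mu\|_*.\tag{11}$$

Thus, for fixed $k_0$, the norm $\|\cdot\|_*$ is equivalent to the dual norm.

### 4.2 Propagation over a fixed length

Fix a large length $T$. A *step* consists of a point $x_\beta$ and a lift of some $x_\alpha$ whose distance from it is within $r_0$ of $T$. There are at most $Ce^{\omega T}$ steps, where $\omega$ bounds the volume growth of $\tilde X$.

For a given step, let $v$ be the direction from $x_\alpha$ to $x_\beta$, and let $\Psi$ be the map of Lemma 2. Let $y(w)$ be the point a distance $T$ before $x_\beta$ on the ray of $w$ through $x_\beta$. Set

$$\kappa(w)=\chi_\alpha(y(w))\,\zeta\big(\|w-w^u(v)\|_\delta^2/\rho^2\big),$$

where the cutoff $\zeta$ equals one on $[0,4]$ and vanishes beyond $9$. By Lemma 2(c), the derivatives of $\kappa$ are bounded independently of $T$.

If an admissible $w$ has a ray from ${\rm supp}\,\chi_\alpha$ to $x_\beta$, then $\nabla S(x_\alpha)=v+O(r_0)$, so the factor $\zeta$ equals one. For large $T$, the image $\Psi(w)$ is admissible. We may therefore define

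$$(\mathcal M\mu)_\beta(F)=\sum_{\rm steps}\mu_\alpha\big(\kappa\;\psi_w(x_\beta)\;F\circ\Psi\big),$$

with $\psi_w$ continued along the rays. The operator $\mathcal M$ is holomorphic in $(k,h)$.

**Lemma 3.** *For each step,*

$$\|\mu_\alpha(\kappa F\psi_w)\|_{L^2(B_\beta)}\le C\max_{|t-T|\le1}e^{-t\,{\rm Im}\,k}\;\|\psi_{\alpha,\kappa F}\|_{L^2(B_\alpha)}+O(k_0^{-1})\|F\|\,\|\mu\|_*.$$

*The constant $C$ is independent of $T$, $J$ and $c_1$.*

This expresses conservation of probability and is proved in appendix B.

**Lemma 4.** *One can choose $J$, $T$ and finitely many tests $F_i$, independent of $k$, such that for large $k_0$*

$$\|\mathcal M\mu\|_*\le\tfrac12\|\mu\|_*+C\max_i\|\psi_{\alpha_i,F_i}\|_{L^2(B_{\alpha_i})}.\tag{12}$$

*Each $F_i$ is smooth, with bounded derivatives, with respect to the weaker norm $\|\cdot\|_\delta$.*

**Proof.** Put $\theta=e^{-\lambda'T}$ and let $\|F\|\le1$. For each step, expand $F$ about the reference point $w'=w^u(v_t)$ of Lemma 2(b), to degree $J-1$.

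On the range of $\Psi$, the $l$-th derivative of the remainder is $O(\theta^{J-l})$. Every derivative of $\Psi$ is $O(\theta)$. By the chain rule, the remainder composed with $\Psi$ and multiplied by $\kappa$ has test norm at most $C_J\theta^J$.

Now $\Psi(w)-w'$ is bounded on the larger ball of radius $20\delta$. In the Taylor polynomial we may therefore replace it by its projection on finitely many monomials, at the cost of another error $\theta^J$. What remains is a combination, with bounded coefficients, of finitely many tests $F_i$. Each is $\kappa$ times a monomial in the coordinates of $\Psi(w)$.

By Lemma 3, the errors summed over all steps contribute at most

$$\big[C_Je^{(\omega+c-J\lambda')T}+O(k_0^{-1})\big]\,\|\mu\|_* .$$

Choose $J>(\omega+c)/\lambda'$, then $T$ large, and apply Lemma 3 to the $F_i$. QED.

For fixed $k$, the last term of (12) is a compact seminorm. Hence $1-s\mathcal M$ is semi-Fredholm for $0\le s\le1$, and $1-\mathcal M$ is Fredholm of index zero. If $c_1$ is large, Lemma 3 gives $\|\mathcal M\|_*<1$ near the top of $\Omega$. By the analytic Fredholm theorem, $(1-\mathcal M)^{-1}$ is meromorphic in $\Omega$ for each $h$.

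### 4.3 Sums over paths

An *emitter* $e$ consists of a closed front

$$\Sigma=\{x\in\tilde X:\ {\rm dist}(z,x)+p(x)=R\}$$

and initial values $S=R$, $a_m=a_m^z+p_m$ and $b_l$ on it. Here $z$ lies in a fundamental domain, and $a_m^z$ belongs to the spherical wave centred at $z$. The functions $p,p_m$ are polynomials, of degree at most $2M'+2$, in the coordinates of a fixed analytic embedding of $X$.

We take $R$ large, and $p,p_m,b_l$ small on a fixed complex neighbourhood of $\Sigma$. Then $\Sigma$ is strictly convex, and the solution exists on its whole exterior. By Lemma 2 its data are admissible wherever $S\ge S_1-2$, for some fixed $S_1$. Let $\vartheta(S)$ increase smoothly from $0$ to $1$ on $[S_1,S_1+\frac14]$.

A *source* $\sigma$ is a finite complex measure on emitters. For a smooth function $G$ on any $Y_r$, put

$$\psi_G[\sigma](x)=\int d\sigma(e)\sum_g\big(\vartheta(S_e)\,G({\rm jet\ of\ }e)\,\psi_e\big)(gx),$$

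$$\mu_\alpha[\sigma](F)=\int d\sigma(e)\sum_g\big(\vartheta(S_e)\psi_e\big)(gx_\alpha)\;F({\rm data\ of\ }e{\rm\ at\ }gx_\alpha).$$

The sums run over deck transformations $g$. For large $c_1$ they converge absolutely near the top of $\Omega$, as does the series for $Z$.

Define the size of the source by

$$s(\sigma)=\sup\Big\|\int H(e)\,\psi_e\,d\sigma(e)\Big\|_{L^2(B)}.$$

The supremum is over lifts $B$ of the $B_\alpha$ and over measurable $H$ with $|H|\le1$, vanishing unless $S_1-1\le S_e\le S_1+T+2$ at the centre of $B$. A sum restricted to this range of $S_e$ will be called a *shell term*. It is entire in $k$. If its amplitude is uniformly smooth in $x$, a Fourier expansion shows that its norm is $O(s(\sigma))$.

Following a ray backwards by $T$ and using $\sum\chi_\alpha=1$, we obtain

$$\mu=\mathcal M\mu+\mu_0,\qquad \|\mu_0\|_*\le Cs(\sigma),\tag{13}$$

where $\mu_0$ consists of shell terms. This continues $\mu[\sigma]$ meromorphically to $\Omega$.

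On $B_\alpha$, the function $\psi_G$ equals $\mu_\alpha(G\psi_w)$ plus a shell term, so it continues as well. Write $\mathcal N=\|\mu[\sigma]\|_*+s(\sigma)$. Then (10) gives

$$\|\psi_G\|\le C\|G\|_{C^{J+d+1}}\,\mathcal N.\tag{14}$$

Here and below $\|\cdot\|$ is the norm of $L^2(X)$, and $G$ is measured on a compact neighbourhood of the admissible jets.

Differentiating term by term near the top of $\Omega$, and then continuing in $k$, we get for a real vector field $\xi$ on $X$

$$\xi\psi_G=ik\,\psi_{(\xi\cdot v)G}+O(\mathcal N),\tag{15}$$

$$(\Delta+k^2)\psi_G=2ik\,\psi_{\mathcal XG}+O(\mathcal N)+O(k_0s(\sigma)).\tag{16}$$

For $G=1$ we have exactly

$$(\Delta+k^2)\psi_1=\psi_\varrho+2ik\,I[\sigma],\qquad \|I[\sigma]\|\le Cs(\sigma).\tag{17}$$

The shell term $I[\sigma]$ comes from differentiating $\vartheta$.

### 4.4 The basic estimate

**Proposition.** *For large $k_0$, every source, and every $k\in\Omega$ away from the poles,*

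$$\mathcal N\le C\big(\|\psi_1[\sigma]\|+s(\sigma)\big).\tag{18}$$

**Proof.** We first reduce the problem to finitely many functions of jets, and then use the flow to make those functions trivial.

*Step 1: reduction to jets.* By (12) and (13),

$$\|\mu\|_*\le C\max_i\|\psi_{\alpha_i,F_i}\|+Cs(\sigma).$$

For $x$ within $\delta$ of $x_\alpha$, let $w_{x,n}$ be the Taylor polynomial of $w$ at $x$ of degree $n$, normalized to vanish at $x_\alpha$. As $n\to\infty$, it converges to $w$ in $\|\cdot\|_\delta$. The convergence holds with all $x$-derivatives and is uniform on bounded sets of $E_\alpha$.

Therefore $F_i(w_{x,n})-F_i(w)\to0$ in the norm used in (10). After a cutoff in $x$, the expression $F_i(w_{x,n})$ is a smooth function $G_i$ on some $Y_r$. For a large fixed $n$ we obtain

$$\|\mu\|_*\le C_1\max_i\|\psi_{G_i}\|+Cs(\sigma).\tag{19}$$

*Step 2: multiplication by functions on the energy shell.* Consider the smooth functions $f(v)$ on the unit tangent bundle such that, for all fixed $G$ and $G'$,

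$$\langle\psi_{fG},\psi_{G'}\rangle=\langle\psi_G,\psi_{\bar fG'}\rangle+o(1)\mathcal N^2 .$$

They form an algebra containing the functions of position. By (15) and integration by parts, it also contains each $\xi\cdot v$. Polynomials in these functions are dense in $C^\infty$, so by (14) the algebra contains every smooth $f$.

Take $f_0>\sup|f|$ and put $f'=(f_0^2-|f|^2)^{1/2}$. Then

$$\|\psi_{fG}\|^2+\|\psi_{f'G}\|^2=f_0^2\|\psi_G\|^2+o(1)\mathcal N^2 .$$

Consequently

$$\|\psi_{fG}\|\le\sup|f|\;\|\psi_G\|+o(1)\mathcal N.\tag{20}$$

*Step 3: transport.* Pair (16) with $\psi_G$ and take imaginary parts. Since $\Delta$ is self-adjoint,

$${\rm Re}\langle\psi_{\mathcal XG},\psi_G\rangle={\rm Im}\,k\,\|\psi_G\|^2+O\big(k_0^{-1}\mathcal N^2+s(\sigma)\mathcal N\big).$$

Apply this to $G\circ\Phi^t$ and integrate in $t$. For each fixed $t$,

$$\|\psi_G\|\le e^{ct}\|\psi_{G\circ\Phi^t}\|+o(1)\mathcal N+C_t\big(s(\sigma)\mathcal N\big)^{1/2}.\tag{21}$$

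*Step 4: contraction.* Fix $\lambda''\in(c,\lambda)$ and a smooth section $z^0(v)$ of $Y_r$. Write

$$G\circ\Phi^t=f_t(v)+H_t(v,z),\qquad f_t(v)=G\big(\Phi^t(v,z^0(v))\big).$$

By Lemma 1, $H_t$ and each of its $z$-derivatives are $O(e^{-\lambda''t})$ on compact sets, while $f_t$ is bounded.

Use a fixed finite partition of unity to trivialize the fibres, cut off outside the admissible jets, and expand in Fourier series in $z$. This gives

$$H_t=\sum_{\mathbf n}f_{t,\mathbf n}(v)\,G_{\mathbf n}(v,z).$$

The $G_{\mathbf n}$ do not depend on $t$, and their norms in (14) grow polynomially in $\mathbf n$. The coefficients satisfy $\sup|f_{t,\mathbf n}|\le C_le^{-\lambda''t}(1+|\mathbf n|)^{-l}$ for every $l$.

For fixed $t$ the series converges in $C^\infty$. We may thus apply (20) to finitely many terms and (14) to the tail, which yields

$$\|\psi_{G\circ\Phi^t}\|\le C\|\psi_1\|+\big(Ce^{-\lambda''t}+o(1)\big)\mathcal N,$$

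with $C$ independent of $t$.

Insert this in (21), and insert the result in (19). Choose $t$ so that $C_1Ce^{(c-\lambda'')t}$ is small, and then take $k_0$ large. The terms containing $\mathcal N$ are absorbed on the left. QED.

## 5 The accuracy of the semiclassical spectrum

The proposition lets us replace the divergent sum over orbits by a finite, nearly Hermitian secular equation. We construct this equation, identify its roots, and compare them with the levels.

### 5.1 A finite secular equation

Let $\Pi$ project on the span $\mathcal V$ of the eigenfunctions with $|k_n-k_0|\le2$. Let $K$ be $\sqrt{-\Delta}$ restricted to $\mathcal V$. For the other eigenfunctions, $|k^2-k_n^2|\ge k_0-1$. Hence (17) improves (18) to

$$\mathcal N\le C\big(\|\Pi\psi_1[\sigma]\|+s(\sigma)\big).\tag{22}$$

For $u\in\mathcal V$, let $\sigma_u$ consist of spherical waves with density $(k_0/2\pi i)^{(d-1)/2}u(z)\,dz$. We smear it by a smooth probability density on perturbations $p,p_m$ of size at most $k_0^{-d-1}$. The smearing is needed only in section 5.2, and it changes shell terms by $O(k_0^{-1})\|u\|$.

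We use two standard facts [19, 20].

- An integral operator with kernel $e^{ik\,{\rm dist}(x,z)}$ times a smooth amplitude, compactly supported off the diagonal in $\tilde X\times\tilde X$, has $L^2$ norm $O(k^{-(d-1)/2})$.
- By Hadamard's parametrix, $\int\vartheta'(t)e^{it(k-\sqrt{-\Delta})}dt$ has a kernel of this type, summed over deck transformations, up to a negligible operator. Its amplitude is $(k/2\pi i)^{(d-1)/2}\big[\vartheta'({\rm dist})\mathcal J^{-1/2}+O(k^{-1})\big]$.

The first fact gives $s(\sigma_u)\le C\|u\|$. Together they show that the matrix $Wu=\Pi I[\sigma_u]$ satisfies

$$W=\int\vartheta'(t)e^{it(k-K)}dt+O(k_0^{-1}).$$

Now $\vartheta'\ge0$ is supported in an interval of length $\frac14$, and $|{\rm Re}\,k-k_n|\le3$ on $\mathcal V$. Therefore $W$ has a bounded inverse.

Define $\Gamma(k,h)u=\Pi\psi_1[\sigma_u]$. Project (17) on $\mathcal V$, and use (14) and (22):

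$$(k^2-K^2)\Gamma u=2ikWu+O(\eta_0)\big(\|\Gamma u\|+\|u\|\big).\tag{23}$$

Here $\eta_0$ is the size of $\varrho$ given after (6).

Since $k^2-K^2=O(k_0)$, equation (23) implies $\|u\|\le C\|\Gamma u\|$. Thus $\Gamma^{-1}$ exists and is bounded away from the poles, so it is holomorphic in $\Omega$. Moreover,

$$D(k,h)\equiv2ik(k+K)^{-1}W\Gamma^{-1}=k-K+O(\eta_0/k_0).\tag{24}$$

### 5.2 Identification of the roots

Choose the allowed $p,p_m$ small and $R$ large, so that all jets of the emitting fronts lie in $\mathcal U$. Polynomials realize arbitrary jets. Hence the map which sends $(z,p,p_m)$ and a point of $\Sigma$ to the jet in $Y$ is a submersion, uniformly in $R$. For large $R$, Lemma 1 shows that its image contains a neighbourhood of the attractor.

A source with a smooth, compactly supported density in these parameters therefore defines a smooth density $f$ on $\mathcal U$. It is the push-forward of $\psi_e\,d{\rm Area}\,d\sigma$.

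By (1), transport along the rays multiplies $\psi_e\,d{\rm Area}$ by $\exp(ikt+\int V\,dt)$. Consequently

$$\langle\mathbf R(k)f,G\rangle=\int_X\psi_G[\sigma]\,dx+\text{an entire function}.\tag{25}$$

In a tensor problem of rank $l$ we multiply $f$ by $db_1\otimes\dots\otimes db_l$, and $G$ denotes the pairing of this tensor with a test section.

These sources detect the whole residue of $\mathbf R$. Indeed, a nonnegative parameter density with $b_0=0$ gives some $f_0$ which vanishes nowhere near the attractor, because $h$ is small. Taking $e^{b_0}-1$ to be a small multiple of a polynomial in the jet gives, by linear combination, $f_0$ times any polynomial. Taking $b_1,\dots,b_l$ to be small multiples of the embedding coordinates gives a spanning set of tensors.

We can thus approximate every smooth section supported near the attractor. Any other compactly supported section is carried there by $\mathcal L^t$, which acts invertibly on the range of the residue.

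*Tensor problems.* Let $\sigma'$ be $\sigma$ with $b_1,\dots,b_l$ set to zero. These functions do not enter $\psi_e$, so $\psi_1[\sigma-\sigma']=0$. By (18), the state $\mu[\sigma-\sigma']$ is bounded and has no poles. The source $\sigma'$ does not contribute to $\psi_G$. By (25), the tensor problems have no poles in $\Omega$.

*Scalar problem.* Fix $h$ and a point of $\Omega$ at which $\det D$ vanishes to order $\nu\ge0$. By the Smith normal form, the principal parts of $\Gamma(k)u(k)$, with $u(k)$ holomorphic, form a space of dimension $\nu$. We claim that ${\rm rank}\,\mathsf P=\nu$.

Given $\sigma$, put $u(k)=\Gamma^{-1}\Pi\psi_1[\sigma]$, so that $\Pi\psi_1[\sigma-\sigma_u]=0$. Equations (22) and (17), applied to $\sigma-\sigma_u$, give

$$\|Wu\|\le Cs(\sigma)+Ck_0^{-1}\big(s(\sigma)+\|u\|\big).$$

Thus $u(k)$ and $\mu[\sigma-\sigma_u]$ are bounded, and hence holomorphic. The map $\mathsf A(k):u'\mapsto\mu[\sigma_{\Gamma^{-1}u'}]$ is also holomorphic, by (22). Therefore

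$$\mu[\sigma]=\mathsf A(k)\,\Gamma(k)u(k)+\text{a holomorphic function}.$$

The residue in (25) is then a linear function of the principal part of $\Gamma u$. This proves ${\rm rank}\,\mathsf P\le\nu$.

Conversely, the smearing makes each $\sigma_u$ a smooth source. Up to a holomorphic term, $\Gamma(k)u(k)$ is obtained from some $\mathbf R(k)f(k)$, with $f$ holomorphic, by pushing forward to $X$ and applying $\Pi$. By the form of the Laurent series, the principal part of $\mathbf R(k)f(k)$ is determined by its residue, which lies in the range of $\mathsf P$. This proves $\nu\le{\rm rank}\,\mathsf P$.

By (9), the ratio $Z/\det D$ is therefore holomorphic and nonzero in $\Omega$ for each $h$. Both this ratio and $D$ are jointly holomorphic in $(k,h)$ near the top of $\Omega$. By Hartogs' lemma they are jointly holomorphic throughout.

We may now substitute (5). **The zeros of the zeta function in $\Omega$, with their multiplicities, are those of**

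$$\det\big(k-K+B(k)\big),\qquad \|B(k)\|\le\eta\equiv Ck_0^{-M-1}.\tag{26}$$

The matrix $B$ is holomorphic in $k$ and continuous in $\tau$. At $\tau=1$ its norm is $O(k_0^{-d})$. Every zero lies within $\eta$ of a level. This proves the continuation and the bound on the imaginary parts.

### 5.3 Comparison of the staircases

Let $x$ be real and not equal to the real part of a zero or a level. Let $A(k)$ be a matrix function which is invertible on the segment from $x-ic/2$ to $x+ic/2$, and close to the identity at both ends. Define the integer

$${\rm ind}\,A=\frac1{2\pi i}\Big[\int d\log\det A-{\rm tr}\log A\big(x+\tfrac{ic}2\big)+{\rm tr}\log A\big(x-\tfrac{ic}2\big)\Big].$$

It is additive under products. Put $\phi(x)={\rm ind}\big[(k-K)^{-1}D\big]$. By the argument principle, $\phi$ jumps by $+1$ for each zero and by $-1$ for each level.

The functions $\phi$ of two overlapping windows thus differ by a constant integer. By continuity this integer does not depend on $\tau$. At $\tau=1$, choose $x$ at distance at least $k_0^{1-d}/C$ from the spectrum, as Weyl's law allows. There $(k-K)^{-1}B$ is small on the whole segment, and both indices vanish.

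The windows therefore fit together. At $\tau=0$, the function $N_{\rm sc}=N+\phi$ is a staircase which counts the zeros of $Z_M$ by their real parts. It fixes the labelling in the theorem.

**Lemma 5.** *Let $n(x)$ be the number of levels within $4\eta$ of $x$. Then*

$$|N_{\rm sc}(x)-N(x)|\le Cn(x).\tag{27}$$

**Proof.** Take a window centred near $x$. Let $K_x$ be $K$ with these $n(x)$ eigenvalues moved to $x+4\eta$, and put $D_x=k-K_x+B$. Factorize

$$(k-K)^{-1}D=\big[(k-K)^{-1}(k-K_x)\big]\,\big[(k-K_x)^{-1}D_x\big]\,\big[D_x^{-1}D\big].$$

The first factor is diagonal, and its index is $O(n(x))$. The second stays within $\frac14$ of the identity on the segment, so its index is zero.

The third factor is $1+D_x^{-1}(K_x-K)$, where $K_x-K$ has rank at most $n(x)$ and norm at most $8\eta$. Call its determinant $\Delta_x(k)$. For $|{\rm Re}\,k-x|\le2\eta$ we have $\|D_x^{-1}\|\le1/\eta$. So $\Delta_x$ is holomorphic there, and $|\Delta_x|\le9^{n(x)}$.

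For $|{\rm Im}\,k|\ge20\eta$ the third factor is within $\frac12$ of the identity. There $|\Delta_x|\ge2^{-n(x)}$, and the trace of the logarithm is a continuous branch of size $O(n(x))$.

It remains to bound the change of $\arg\Delta_x$ on the part $|{\rm Im}\,k|\le20\eta$ of the segment. Backlund's application of Jensen's formula [22, §9.4] bounds it by a constant times the logarithm of the ratio of the upper and lower bounds just found. The constant is absolute because the geometry is fixed in units of $\eta$. The change is thus $O(n(x))$. QED.

### 5.4 Individual levels

Divide $[k,k+1]$ into cells of length $10\eta$, with generic endpoints. Let $\Lambda$ be large but at most a fixed multiple of $\log k$. Suppose that $p$ levels in the cell ending at $x_0$ satisfy ${\rm Re}\,k_n^{\rm sc}>k_n+\Lambda\eta$. Let $n$ be the least of their indices, and put $f(x)=N(x)-n+1$. Then $f(x_0)\ge p$.

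For $x_0+5\eta\le x\le x_0+(\Lambda-10)\eta$ we have $N_{\rm sc}(x)\le n-1$. Hence (27) gives

$$f(x)\le C\big[f(x+5\eta)-f(x-5\eta)\big].$$

Since $f$ is increasing, it grows by a factor of at least $1+1/C$ over each length $10\eta$. It follows that

$$p\le Ce^{-\Lambda/C}\;\#\{l:\ x_0-10\eta\le k_l\le x_0+\Lambda\eta\}.$$

When we sum over the cells, each level is counted $O(\Lambda)$ times. The total is at most $C\Lambda e^{-\Lambda/C}k^{d-1}$. Displacements to the left are treated in the same way, and the imaginary parts are at most $\eta$.

After adjusting $C$, this is (3) for $\Lambda$ up to a large multiple of $\log k$. At that value the bound is below one, so the set is empty there and for all larger $\Lambda$. The theorem is proved.

### 5.5 A check in constant curvature

For curvature $-1$, the unstable solution of (1) has $a_m$ proportional to $S$. The exponent in (2) becomes $iL_j\,r_M(k)$, where $r_M$ is the expansion of $\sqrt{k^2-(d-1)^2/4}$ through order $k^{-M}$. So $Z_M(k)=Z_0(r_M(k))$.

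In this case $Z_0$ is Selberg's zeta function, whose high-lying zeros are $\sqrt{k_n^2-(d-1)^2/4}$ [23]. For even $M$ the zeros of $Z_M$ are therefore displaced from the levels by asymptotically a nonzero multiple of $k_n^{-M-1}$. For these $M$, the power in the theorem cannot be improved in general.

## 6 Summary

We have shown that periodic orbits determine the individual high-lying levels of a negatively curved analytic manifold. Each $\hbar$ correction improves the bound by one power of $\hbar$, in spite of the divergence of the orbit sum. After $d-1$ corrections, every level is reproduced to a vanishing fraction of the mean spacing. For these systems, a proved error that tends to zero takes the place of the numerically supported logarithmic bound of [3].

The essential step was the proposition of section 4.4. A weighted sum over paths cannot be much larger than the unweighted sum, because the weights depend on the shape of a front and hyperbolicity erases that shape.

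Three questions remain open. We do not know whether analyticity of the metric can be dropped. Our bounds make no use of averaging, so fewer corrections may suffice for typical levels. Finally, an extension to the Sinai billiard would have to include diffractive orbits, for which Lemma 2 fails.

## Appendix A: Contraction of analytic fronts

We prove Lemma 2 by the graph transform method. By compactness and analyticity, the metric in Fermi coordinates is holomorphic and uniformly bounded in a complex tube of fixed width.

Use the longitudinal coordinate $t$ as time. Let $U(t)\ge\lambda$ be the unstable solution of the Riccati equation, and put $q=\nabla_yS-Uy$. The ray equations are

$$\dot y=Uy+q+O_2,\qquad \dot q=-Uq+O_2,$$

where $O_2$ vanishes to second order in $(y,q)$.

Choose $\delta_1$ so that the derivatives of $O_2$ are negligible against $\lambda$ for $|y|\le\delta_1$ and $|q|\le\lambda\delta_1$. For two complex rays in this tube, the inequality $|\delta q|\le\frac\lambda4|\delta y|$ is preserved. While it holds, $\frac d{dt}|\delta y|\ge\frac\lambda2|\delta y|$.

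*The phase.* Consider a holomorphic graph $q=f(y)$ over $|y|\le s$, with slope at most $\lambda/4$ and $|f(0)|\le\lambda s/8$. On its boundary, $\frac d{dt}|y|\ge\frac\lambda2|y|$. It therefore evolves into graphs with the same slope bound, over balls which grow to radius $\delta_1$.

For two such graphs we have, along the rays of the first,

$$\frac d{dt}(f-\tilde f)=-\big(U+D\tilde f+O(\delta_1)\big)(f-\tilde f).$$

So they approach each other at the rate $e^{-\lambda t/2}$. Comparison with the graph $f-f(0)$, which keeps passing through the origin, shows that $f(0)$ decays at this rate too.

By the eikonal equation, the whole of $\nabla S$ forgets its initial value at the same rate. Rays followed backwards from a common ball also converge at this rate.

*The amplitudes.* Each remaining equation has the form $\nabla S\cdot\nabla a=\varphi$, where $\varphi$ is a holomorphic expression in derivatives of earlier unknowns. Integrate it along the backward rays from $(t,y)$ and from $(t,0)$, and subtract.

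At time $t'$ the two integrands differ by $O(e^{-\lambda(t-t')/2})$. Hence $a(t,y)-a(t,0)$ stays bounded, in a slightly thinner tube which allows Cauchy estimates for $\varphi$.

Now compare two solutions whose earlier unknowns differ by $O(e^{-\lambda_1t'})$, with $\lambda_1\le\lambda/2$. Their backward rays from a common endpoint differ by $O(e^{-\lambda t'/2})$ at time $t'$. The two values of $a(t,y)-a(t,0)$ therefore differ by at most

$$Ce^{-\lambda t/2}+C\int_0^t\min\big(e^{-\lambda(t-t')/2},\,e^{-\lambda_1t'}\big)\,dt'\le Ce^{-\lambda_1t/2}.$$

A finite induction gives a rate $\lambda'>0$ for all components. Complex values of $t$ near the real axis are reached by solving the equations for a short complex time.

*Conclusion.* A spherical wave of large radius has a graph through the origin. By Lemma 1, its slope is small on a small ball. The contraction just proved gives (a).

The limiting graph has zero slope at the origin. For $\delta\ll\delta_1$ and small $\rho$, the data in (b) thus satisfy the hypotheses on $f$, with $s$ comparable to $\delta$. This gives (b).

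Holomorphic dependence on $w$ follows from that of the ray equations. Convexity follows because the transverse Hessian of $S$ is close to $U\ge\lambda$, and the Hessian vanishes along the rays. This gives (c). QED.

## Appendix B: Propagation of superpositions

We prove Lemma 3. For real $w$ in the support of $\kappa$, the phase is convex on $B_\alpha$, so its rays form no caustics. They also do not meet again. Indeed, a ray reaching $x$ passes through a critical point of the convex function $S(y)+{\rm dist}(y,x)$, and this determines the ray.

Choose $\chi_*\in C_0^\infty(B_\alpha)$, with $0\le\chi_*\le1$, equal to one within $\delta/4$ of $x_\alpha$. Cover $B_\beta$ by a fixed number of balls $B'$ of radius $\delta/8$. By Lemma 2(c), for each $B'$ there is a time $t$ with $|t-T|\le1$ and the following property. For all $w$ in the support of $\kappa$, the rays through a neighbourhood of $B'$ were in the region $\chi_*=1$ a time $t$ earlier.

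Let $\mathsf U_t=\exp[it(\Delta+k_0^2)/2k_0]$, which is unitary on $L^2(\tilde X)$. For a wave $e^{ik_0S}A$, the corresponding Schrödinger equation reads

$$\partial_tA=-\nabla S\cdot\nabla A-\tfrac12\Delta S\,A+\frac i{2k_0}\Delta A .$$

Solve it in powers of $1/k_0$, to a high finite order, starting from $\chi_*\psi_w$. By (1) and Duhamel's formula, on $B'$ we have

$$e^{it(k-k_0)}\,\mathsf U_t(\chi_*\psi_w)=\big(1+k_0^{-1}H(w,x)\big)\psi_w+\mathcal R_w .$$

The function $H$ is smooth in $(w,x)$, uniformly in $k_0$. Each derivative of the remainder with respect to $w$ costs at most one power of $k_0$. By taking the order high enough, we make $\mathcal R_w$ and its first $J$ derivatives $O(k_0^{-J-d-2})$ in $L^2$.

Multiply by $\kappa F$ and apply $\mu_\alpha$. The left side has norm at most $e^{-t\,{\rm Im}\,k}\|\psi_{\alpha,\kappa F}\|_{L^2(B_\alpha)}$. By (11), the remainder contributes $O(k_0^{-1})\|F\|\,\|\mu\|_*$.

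Expanding $H$ in a Fourier series in $x$ bounds its contribution by $O(k_0^{-1})\|F\|\,\mathcal E$, where

$$\mathcal E=\sup_{\|F'\|\le1}\|\mu_\alpha(\kappa F'\psi_w)\|_{L^2(B_\beta)}<\infty .$$

Sum over the balls $B'$ and take the supremum over $\|F\|\le1$. For large $k_0$ this gives $\mathcal E=O(1)\|\mu\|_*$. Inserting that bound in the inequality for a single $F$ proves the lemma. QED.

## References

1. M. C. Gutzwiller, *Chaos in Classical and Quantum Mechanics* (Springer, 1990).
2. H. Primack and U. Smilansky, On the accuracy of the semiclassical trace formula, J. Phys. A **31** (1998) 6253.
3. H. Primack and U. Smilansky, The quantum three-dimensional Sinai billiard: a semiclassical analysis, Phys. Rep. **327** (2000) 1; arXiv:chao-dyn/9907006.
4. P. Dahlqvist, Error of semiclassical eigenvalues in the semiclassical limit, arXiv:chao-dyn/9812017.
5. L. Kaplan, Semiclassical accuracy in phase space for regular and chaotic dynamics, arXiv:nlin/0406054.
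6. P. Gaspard and D. Alonso, Phys. Rev. A **47** (1993) R3468.
7. G. Vattay and P. E. Rosenqvist, Phys. Rev. Lett. **76** (1996) 335; arXiv:chao-dyn/9509015.
8. F. Faure, Semi-classical formula beyond the Ehrenfest time in quantum chaos (I), arXiv:nlin/0610004.
9. J. Moy, A long time Gutzwiller trace formula for perturbations of Schrödinger operators near Anosov energy levels, arXiv:2610.09046.
10. F. Faure and M. Tsujii, The semiclassical zeta function for geodesic flows on negatively curved manifolds, Invent. Math. **208** (2017) 851.
11. F. Faure and M. Tsujii, Prequantum transfer operator for symplectic Anosov diffeomorphism, arXiv:1206.0282.
12. F. Faure, Emergence of wave dynamics from Anosov geodesic flows, arXiv:2612.51051.
13. S. Dyatlov and C. Guillarmou, Pollicott–Ruelle resonances for open systems, Ann. Henri Poincaré **17** (2016) 3089; arXiv:1410.5516.
14. P. Cvitanović and G. Vattay, Phys. Rev. Lett. **71** (1993) 4138.
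15. S. Gouëzel and C. Liverani, Banach spaces adapted to Anosov systems, Ergodic Theory Dynam. Systems **26** (2006) 189.
16. M. Ikawa, Ann. Inst. Fourier **38** (1988) 113.
17. J. Sjöstrand and M. Zworski, Elementary linear algebra for advanced spectral problems, Ann. Inst. Fourier **57** (2007) 2095.
18. W. Kahan, Spectra of nearly Hermitian matrices, Proc. Amer. Math. Soc. **48** (1975) 11.
19. P. Bérard, On the wave equation on a compact Riemannian manifold without conjugate points, Math. Z. **155** (1977) 249.
20. C. D. Sogge, *Fourier Integrals in Classical Analysis* (Cambridge University Press, 1993).
21. F. W. Wilson, Smoothing derivatives of functions and applications, Trans. Amer. Math. Soc. **139** (1969) 413.
22. E. C. Titchmarsh, *The Theory of the Riemann Zeta-Function*, 2nd ed. (Oxford University Press, 1986).
23. U. Bunke and M. Olbrich, *Selberg Zeta and Theta Functions* (Akademie Verlag, 1995).
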